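\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Xm}{\mathfrak{X}^1_\mu(M)}
\newcommand{\Xa}{\mathfrak{X}^1(M)}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\co}{\mathfrak{m}}

\title{\textbf{Dominated splittings and $C^1$-robust transitivity of volume-preserving flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $C^1$-robustly transitive divergence-free vector fields form an open and dense subset of the set of nonsingular divergence-free vector fields whose linear Poincar\'e flow has a dominated splitting. Stable ergodicity is dense in the same set. For an open and dense set of partially hyperbolic divergence-free vector fields, transitivity also survives perturbations that do not preserve volume.
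\end{abstract}

\emph{keywords:} Volume-preserving flows; Robust transitivity; Dominated splitting; Stable ergodicity; Random perturbations.

\section{Introduction and statement of the results}

A system that stays transitive after every $C^1$-small perturbation has some hyperbolicity. This principle goes back to Ma\~n\'e (\cite{M}) on surfaces, and Bonatti, D\'\i az and Pujals (\cite{BDP}) obtained a dominated splitting for diffeomorphisms in every dimension. The versions for flows are due to Doering (\cite{D}), Vivier (\cite{V}) and Bonatti, Gourmelon and Vivier (\cite{BGV}). For volume-preserving flows, Arbieto and Matheus (\cite{AM}) settled dimension three. In higher dimension Bessa and Rocha (\cite{BR1}) showed that a robustly transitive field has no singularities and that, if it is of class $C^4$, its linear Poincar\'e flow has a dominated splitting.

The converse has been studied mostly for conservative diffeomorphisms. Among the partially hyperbolic ones, robust transitivity within the conservative class is $C^1$-dense by the work of Dolgopyat and Wilkinson (\cite{DW}), and stable ergodicity is $C^1$-dense by that of Avila, Crovisier and Wilkinson (\cite{ACW}). When the center is one-dimensional, Crovisier and Potrie (\cite{CP}) also allow dissipative perturbations. Recently Rodriguez Hertz (\cite{RH}) announced that domination alone suffices for the density of stable ergodicity, as conjectured by her and in \cite{ACW}. Her statement concerns the perturbations of class $C^2$ of a diffeomorphism.

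Here we prove the converse of the theorem of Bessa and Rocha, in every dimension, without assuming any uniformly hyperbolic subbundle, and for all conservative perturbations of class $C^1$. We also remove their $C^4$ hypothesis.

\bigskip

Let $M$ be a closed connected Riemannian manifold of dimension $d+1\geq4$, with normalized volume $\mu$. We write $\Xa$ for the space of $C^1$ vector fields with the $C^1$-topology, and $\Xm$ for the subspace of divergence-free ones. The $C^\infty$ fields are dense in $\Xm$ (Zuppa, \cite{Z}). A field is \emph{transitive} if its flow $X^t$ has a dense orbit. The interior $\cT$, in $\Xm$, of the set of transitive fields is the set of \emph{$C^1$-robustly transitive} fields.

If $X$ has no singularities, its \emph{linear Poincar\'e flow} $P^t_X$ acts on $N=X^\perp$ by $DX^t$ followed by orthogonal projection. Put $\co(A)=\|A^{-1}\|^{-1}$. A continuous invariant splitting $N=E\oplus F$ into nonzero subbundles is \emph{dominated} if, for some $C,c>0$,
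$$\|P^t_X|_{E_x}\|\leq Ce^{-ct}\,\co(P^t_X|_{F_x})\qquad(x\in M,\ t\geq0).$$
Let $\cD\subset\Xm$ be the open set of nonsingular fields that have such a splitting. A field in $\cD$ is \emph{nonuniformly Anosov} if, for one of these splittings, the Lyapunov exponents are almost everywhere negative along $E$ and positive along $F$.

\begin{theorem}\label{T1}
The set $\cT$ is an open and dense subset of $\cD$. Moreover, $\cD$ has an open and dense subset whose elements are nonuniformly Anosov and whose elements of class $C^2$ are ergodic.
\end{theorem}

In general $\cT\neq\cD$: the suspension of the product of an Anosov toral automorphism with the identity of a torus is in $\cD$ and is not transitive.

We call $X\in\cD$ \emph{partially hyperbolic} if it has a dominated splitting with $E$ uniformly contracted, and one with $F$ uniformly expanded. The center may have any dimension.

\begin{theorem}\label{T2}
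Every field in an open and dense subset of the partially hyperbolic fields of $\Xm$ has a neighbourhood in $\Xa$ consisting of transitive fields.
\end{theorem}

We do not know whether Theorem~\ref{T2} extends to all of $\cD$. Its proof also gives the following.

\begin{corollary}\label{C1}
Let $X$ be generic in $\cD$, and suppose that it has a dominated splitting with $F$ uniformly expanded. Then, on every corresponding strong unstable leaf, Lebesgue almost every point has a forward orbit that is equidistributed for $\mu$.
\end{corollary}

Our perturbation consists of independent random translations in small cubes of many sizes. We take this kind of perturbation from the proof by Tang and Li (\cite{TL}) that $C^1$-generic conservative diffeomorphisms are ergodic. From them we also take the idea of redrawing the finest scale at each step, and of comparing the resulting Markov chain with true orbits until a close return occurs. They need to control orbits that are typical for the volume, whereas we must control every unstable disc. The two steps that achieve this are an isoperimetric inequality for sets of every size (Lemma~\ref{iso}) and a concentration estimate that holds on all discs at once (Lemma~\ref{freeze}). Hyperbolic times come from \cite{ABV}. The fact that $E$ contracts while one waits for a hyperbolic time of $F$ is also exploited in \cite{RH}. No result of \cite{TL} or \cite{RH} is used.

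Section~\ref{tour} reduces the theorems to three propositions. Section~\ref{pl} contains the perturbation lemmas, from which the main proposition is derived in Section~\ref{main}. The other two propositions are proved in Section~\ref{rest}.

\section{A tour of the proofs}\label{tour}

The letters $C$ and $c$ denote large and small positive constants that may change from line to line. The distance between two probabilities on $M$ is the supremum of the differences of their integrals over $1$-Lipschitz functions. An orbit segment is \emph{$\beta$-typical} if its empirical measure is at distance less than $\beta$ from $\mu$.

Let $X\in\cD$, with splitting $E\oplus F$. A \emph{rate function} for $(X,F)$ is a Lipschitz function $\varphi$ such that $\co(P^t_X|_{F_x})\geq C^{-1}\exp\int_0^t\varphi(X^sx)\,ds$ for all $x$ and $t\geq0$. Fix one, and fix $\chi>0$. Along the orbit of $x$ under a field $Y$ put
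$$S(t)=\int_0^t\big(\varphi(Y^sx)-\chi\big)\,ds,\qquad S^*(t)=\max_{[0,t]}S.$$
The time $t$ is \emph{hyperbolic} if $S(t)=S^*(t)$, and \emph{almost hyperbolic} if $S(t)\geq S^*(t)-1$.

We identify a small ball of $N_x=X(x)^\perp$ with its image under the exponential map. For $Y$ near $X$, the balls of a small radius $r_2$ along a $Y$-orbit form its \emph{tube}, and $Y$ defines \emph{holonomies} between them. The \emph{cone} is $\{|v_E|<|v_F|/2\}$. An \emph{$F$-manifold} is a $C^1$ submanifold of dimension $\dim F$ whose nonzero tangent vectors project along $Y$ into the cone. Near any of its points $x$, we can slide it along orbits onto a graph over a ball of $F_x$ whose chords lie in the cone. The next lemma collects standard facts.

\begin{lemma}\label{geo}
There are a neighbourhood $\cU$ of $X$ in $\Xa$ and $0<r_0<r_2$ with the following properties, for $Y\in\cU$ and any such graph $D$ through $x$.
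\begin{enumerate}
\item For $t\geq C$, the part of $D$ that stays in the tube up to time $t$ is sent by the holonomy onto a $\frac14$-Lipschitz graph over a subset of $F_{Y^tx}$, with Jacobian at least $C^{-1}e^{ct}$.
\item Let $t$ be almost hyperbolic, and large in terms of the radius of $D$. For $r\leq2r_0$, a neighbourhood $V(x,t,r)$ of $x$ in $D$ stays in the tube and is sent onto a graph $D(x,t,r)$ over the ball of radius $r$. The inverse holonomy from time $t$ to time $s$ has Lipschitz constant at most $Ce^{-\chi(t-s)/2}$ on this graph.
\item Let $Y',x',D'$ be other such data with $\|Y-Y'\|_{C^0}+d(x,x')\leq e^{-Ct}$. If $D(x,t,r_0)$ and $D'(x',t,2r_0)$ are defined and $t$ is large, there is a $C$-bi-Lipschitz embedding of the first into the second that moves points by at most $e^{-ct}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $|\det P^t_X|$ is bounded away from $0$ and $\infty$, domination makes the Jacobian along $F$ grow exponentially. So there is $\tau$ such that, for $t\in[\tau,2\tau]$, the map $P^t_X$ sends the cone into the cone of slope $1/8$, multiplies by at least $4$ the volume of the $\dim F$-planes in the cone, and has conorm on $F$ larger than both $4\|P^t_X|_E\|$ and $\exp(\int_0^t\varphi-\chi t/4)$. Choose $r_2$ and $\cU$ so that the holonomies over such times are $C^1$-close to these linear maps, and cut $[0,t]$ into such intervals. By the mean value theorem the estimates pass to chords, with a slight loss. This gives (1). It also shows that chords in the cone are expanded by $C^{-1}e^{\chi(t-s)/2}$ between $s$ and an almost hyperbolic time $t$. The graph transform then gives (2), with $r_0\ll r_2$.

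For (3), suppose first that $Y=Y'$ and $x=x'$, and match the points with equal $F$-coordinate. Their chord lies outside the cone at all earlier times, so on each interval its $E$-component grows by at most about $\|P_X|_E\|$. Initially, both points are at a distance from $x$ of at most $Cr_0$ divided by the product of the expansions along $F$. Domination gives the bound. In the general case Gronwall's inequality adds errors of size at most $e^{-t}$.
\end{proof}

By (2), the points of $V(x,t,2r_0)$ cross $N_{Y^sx}$ at time $s+O(1)$. For the same reason, the integrals of a $1$-Lipschitz function along their orbits, over any subinterval of $[0,t]$, differ by at most $C$. We refer to this as \emph{shadowing}.

The theorems follow from the next three propositions.

\begin{proposition}\label{P1}
$\cT\subset\cD$.
\end{proposition}

\begin{proposition}\label{P2}
Let $X\in\cD$ be $C^\infty$, let $F,\varphi,\chi$ be as above, and let $\beta>0$. There are a $C^\infty$ field $Z\in\cD$ arbitrarily $C^1$-close to $X$, a number $T>0$ and a neighbourhood $\cV$ of $Z$ in $\Xa$ with the following properties.
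\begin{enumerate}
\item The points whose $Z$-orbit is $\beta$-typical on $[0,T]$ have measure larger than $1-\beta$.
\item Let $Y\in\cV$ and let $D$ be an $F$-manifold. For Lebesgue almost every $x\in D$ with an unbounded set of hyperbolic times, there are times $t_i$ such that
$$t_{i+1}\geq t_i+T,\qquad S(t_i)\geq S^*(t_i)-\beta T,\qquad S^*(t_{i+1})\leq S^*(t_i+T)+\beta T,$$
and, for large $k$, at most $\beta t_k/T$ of the segments $[t_i,t_i+T]$ with $i<k$ fail to be $\beta$-typical.
\end{enumerate}
\end{proposition}

By Fubini's theorem, the conclusion of (2) also holds for $\mu$-almost every point with an unbounded set of hyperbolic times.

\begin{proposition}\label{P3}
A generic field in $\cD$ is ergodic and nonuniformly Anosov.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{P1}, it is enough to find open sets with the required properties arbitrarily near a field $X_0$ given by Proposition~\ref{P3}. Let $E\oplus F$ be its nonuniformly Anosov splitting. The functions $\tau^{-1}\log\co(P^\tau_{X_0}|_F)$ and $-\tau^{-1}\log\|P^\tau_{X_0}|_E\|$ are uniformly bounded and converge almost everywhere to positive constants as $\tau\to\infty$. For large $\tau$ their sum exceeds a fixed positive number. By superadditivity they satisfy the inequality required of a rate function, for $(X_0,F)$ and $(-X_0,E)$ respectively. Take $\chi$ small and then $\tau$ large, and smooth and lower the two functions slightly. We get Lipschitz functions $\varphi^F,\varphi^E$, which are rate functions for all fields of $\cD$ near $X_0$, such that
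\begin{equation}\label{rates}
\varphi^E+\varphi^F\geq3\chi,\qquad\int\min(\varphi^F,2\chi)\,d\mu>1.9\chi,\qquad\int\min(\varphi^E,2\chi)\,d\mu>1.9\chi.
\end{equation}
Let $r_0$ be given by Lemma~\ref{geo} for $\pm X_0$, and fix $\beta$ small in terms of these data. Apply Proposition~\ref{P2} with $\varphi^F$ to a smooth field near $X_0$, and then with $\varphi^E$ to the opposite of the resulting field. We obtain an open set $\cV\subset\Xa$, close to $X_0$ and meeting $\cD$, on which item (2) holds in both directions of time. Let $Y\in\cV\cap\Xm$ and put $\psi=\min(\varphi^F,2\chi)$.

\emph{Hyperbolicity.} We claim that $\limsup t^{-1}\int_0^t\varphi^E\geq1.5\chi$ along almost every forward orbit. If the hyperbolic times of $\varphi^F$ are bounded, then $S$ is bounded above and the claim follows from $\varphi^E+\varphi^F\geq3\chi$. Otherwise, since $(\chi-\varphi^F)_+\leq2\chi-\psi$, we have
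$$S(t_{i+1})-S(t_i+T)\leq2\beta T+\int_{t_i}^{t_i+T}(2\chi-\psi).$$
Using $\varphi^E\geq2\chi-(\varphi^F-\chi)$ on $[t_i+T,t_{i+1}]$, we get
$$\int_{t_i}^{t_{i+1}}\varphi^E\geq2\chi(t_{i+1}-t_i-T)-2\beta T+\int_{t_i}^{t_i+T}(\varphi^E+\psi-2\chi).$$
By \eqref{rates}, the last integral is at least $(1.8\chi-C\beta)T$ on a typical segment. It is at least $-CT$ on the others. Summing over $i<k$ proves the claim. The symmetric claim holds for $\varphi^F$ along backward orbits. As $Y$ preserves $\mu$, forward and backward averages exist and agree almost everywhere. So both functions have averages at least $1.5\chi$, and $Y$ is nonuniformly Anosov.

\emph{Transitivity.} For almost every $x$ we now have $S(t_k)\geq0.4\chi t_k$ for large $k$, while $S^*(t_{i+1})-S^*(t_i)\leq CT$. Hence $k\geq ct_k/T$, and infinitely many of the segments $[t_i,t_i+T]$ are $\beta$-typical. On an excursion of $S$ below $S^*$, and on any initial part of it, the integral of $\psi-\chi$ is nonpositive. Therefore
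\begin{equation}\label{pliss}
\chi\cdot\mathrm{Leb}\{\text{hyperbolic times in }[t,t']\}\geq\int_t^{t'}(\psi-\chi)-\big(S^*(t)-S(t)\big).
\end{equation}
So hyperbolic times fill more than $3/4$ of each of these typical segments. The same holds, with $\varphi^E$, on the backward orbit of almost every $y$.

Take one such segment for $x$ and one for $y$. Their empirical measures are $2\beta$-close, so the two sets of positions occupied at hyperbolic times are at distance at most $4\beta$. Take any $F$-manifold through $x$ and any $E$-manifold through $y$. If the segments are late enough, Lemma~\ref{geo}(2) gives an $F$-graph and an $E$-graph of radius $r_0$ whose centers are within $5\beta\ll r_0$. After a short slide along the flow they intersect transversally. Thus the forward orbit of any neighbourhood of $x$ meets any neighbourhood of $y$, and $Y$ is transitive.

\emph{Ergodicity.} Let $Y$ be $C^2$. Applying the last step to Pesin manifolds (\cite{P}), we find that for almost all $x,y$ the weak unstable manifold $W^u(x)$ meets the weak stable manifold $W^s(y)$ transversally. We finish with the Hopf argument of \cite{RRTU}. By absolute continuity, almost every point of $W^u(x)$ has the forward Birkhoff averages of $x$, and likewise for $y$. Almost every $y$ is recurrent inside a Pesin block that meets each neighbourhood of $y$ in $W^u(y)$ in positive leaf volume. By the inclination lemma, $W^u(x)$ contains discs converging to $W^u_{loc}(y)$. The stable holonomy of the block is absolutely continuous, so a subset of $W^u(x)$ of positive leaf volume has the forward averages of $y$. Hence $x$ and $y$ have the same averages.
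\end{proof}

\begin{proof}[Proofs of Theorem~\ref{T2} and Corollary~\ref{C1}]
If $F$ is uniformly expanded, we can use Proposition~\ref{P2} with a constant function $\varphi\equiv2\chi$. All times are then hyperbolic and $t_{i+1}-t_i\leq(1+\beta/\chi)T$. So for every $Y\in\cV$ and almost every point of every $F$-manifold, all long segments $[0,t]$ are $C\beta$-typical. As $\beta$ is arbitrary, a countable intersection of open and dense sets gives Corollary~\ref{C1}.

Now let $X_0$ be partially hyperbolic and as in Proposition~\ref{P3}, and choose $\varphi^E,\varphi^F,r_0$ as in the previous proof. Apply what we have just shown to the uniformly expanded bundle, and then to the uniformly contracted one. We get an open subset of $\Xa$, near $X_0$ and meeting $\Xm$, in which almost every orbit is $C\beta$-typical on $[0,t]$ and on $[-t,0]$ for all large $t$. By \eqref{rates} and \eqref{pliss}, late hyperbolic times of $\varphi^F$, respectively $\varphi^E$, fill more than $3/4$ of these segments. The intersection argument above gives transitivity.
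\end{proof}

\section{Perturbation lemmas}\label{pl}

\subsection{The random vector field}

Fix a $C^\infty$ field $X\in\cD$. The usual construction of cross-sections (see \cite{BW}) gives $t_0>0$, a finite union $\Sigma$ of small open transversal discs with disjoint closures, called \emph{pieces}, and a compact set $\Sigma^0\subset\Sigma$ with two properties. Every orbit arc of duration $t_0/3$ meets the interior of $\Sigma^0$, and two visits to one piece are more than $t_0$ apart. We may assume that both properties survive $C^0$-small perturbations. Fix $n_*$ such that any $n_*$ consecutive visits to $\Sigma$ include a visit to $\Sigma^0$.

We regard $\Sigma$ as an open subset of $\mathbb{R}^d$, with the pieces at mutual distance larger than $1$. The coordinates are chosen so that the flux of $\mu$ is a multiple of Lebesgue measure $m$, and $m(\Sigma)=1$. We take $\Sigma^0$ to be a finite union of cubes. The return map $\Pi$ of $X$ preserves $m$. We fix an embedded flowbox $\Sigma\times[0,\tau_0]$ in which $X=\partial_t$.

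Let $\ell$ be a large integer. From now on the constants do not depend on $\ell$, and $o(1)$ refers to $\ell\to\infty$. Put
$$\delta=2^{-\ell},\qquad b=\log\ell,\qquad a_\lambda=\lambda\ell^{-3}.$$
A \emph{scale} is a number $\lambda=2^{-i}\in[\delta,1/\ell]$. It has $2^d$ \emph{layers}, namely the grids of side $\lambda$ shifted by the vectors of $\{0,\lambda/2\}^d$. A \emph{$\lambda$-cell} is a cube of one of these grids that meets $\Sigma^0$, and its \emph{core} is the concentric cube of side $0.6\lambda$. Every ball $B(x,a_\lambda)$ with $x\in\Sigma^0$ lies in a core.

Each $\lambda$-cell $Q$ receives an independent \emph{parameter} $\xi_Q$, uniformly distributed in $B(0,a_\lambda)$. By rescaling a fixed model, we get a smooth divergence-free field on $\Sigma$, linear in $\xi_Q$, which equals $\xi_Q$ on the concentric cube of side $0.8\lambda$ and is supported in that of side $0.9\lambda$. Divide $[0,\tau_0]$ into equal intervals, one for each layer, \emph{with the finer scales first}. In each interval add to $X$ the fields of that layer, multiplied by a bump function of $t$ with integral one. The result is a smooth divergence-free field $Z$ with
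\begin{equation}\label{size}
\|Z-X\|_{C^1}\leq C\ell^{-2},\qquad\|Z-X\|_{C^2}\leq C\ell^{-2}/\delta.
\end{equation}
Its return map $g$ is the composition of the time-one maps of the layers, followed by $\Pi$. It preserves $m$. A point has moved by at most $Ca_\lambda$ when it reaches a layer of scale $\lambda$. This has two consequences.
\begin{description}
\item (a) The point $g(x)$ depends only on the parameters of the cells containing $x$. In particular the set $g(Q)$ does not depend on $\xi_Q$.
\item (b) On the core of a $\lambda$-cell $Q$ we have $g(x)=g_2(g_1(x)+\xi_Q)$, where $g_1,g_2$ preserve $m$ and do not depend on $\xi_Q$, and $g_1$ is $2$-Lipschitz.
\end{description}
So if only $\xi_Q$ is random and $x$ is in the core, $g(x)$ has density at most $Ca_\lambda^{-d}\one_{g(Q)}$. If $x'$ is also in the core and $|x-x'|\leq a_\lambda/2$, the two laws overlap: for every measurable $A$,
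\begin{equation}\label{overlap}
\PP(g(x)\notin A)+\PP(g(x')\in A)\geq2^{-d}.
\end{equation}

We consider \emph{paths} $x_{j+1}=g(x_j)$ in which some scales are \emph{refreshed}, meaning that their parameters are drawn anew at each step. The other scales are \emph{frozen}. A path is interpolated by a \emph{trajectory} $x(t)$ in $M$. By Gronwall's inequality, two trajectories that share frozen parameters at all scales larger than $\lambda$ satisfy
\begin{equation}\label{gron}
d(x(t),y(t))\leq Ce^{C|t|}\big(d(x(0),y(0))+\lambda\big).
\end{equation}
By \emph{the chain} we mean the Markov chain in which only the scale $\delta$ is refreshed. It depends on the frozen parameters and has $m$ as a stationary measure. We write $\PP_m$ for the law of a two-sided stationary path.

\subsection{Close returns}

A scale $\lambda$ is \emph{small} if $u=\log(1/\lambda)\geq\ell/b^4$. For a small scale put
$$j_1=u/b^2,\qquad j_2=u/b^{1/2},\qquad j_3=\lfloor c_0u\rfloor,\qquad T_\lambda=\exp(u/b^{5/2}),$$
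where $c_0$ is a small constant.

\begin{lemma}\label{spread}
Let $\lambda$ be small, suppose that no larger scale is refreshed, and give the frozen parameters arbitrary values. Let $B,B'\subset\Sigma$ have diameter at most $2d\lambda$.
\begin{enumerate}
\item $\PP_m(x_0\in B,\ x_j\in B')\leq C\lambda^de^{-cj}$ for $0\leq j\leq j_3$.
\item If $\lambda$ is refreshed, then $\PP(x_j\in B')\leq\ell^Ce^{-c\min(j,j_3)}$ for every $x_0$ and every $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{gron} and the choice of $c_0$, the trajectories from $B$ stay for $j_3$ steps in a tube of radius $\sqrt\lambda$ around one of them. Whenever this tube meets the support of the perturbation, all of it crosses $\Sigma$ there. So we may attach the refreshed parameters to the passages of the tube, without changing the law of any path. Fix these parameters. Slide $B$ into a normal disc and slice it by planes parallel to $F$. The tube passes by $B'$ at most $Cj$ times during $[cj,Cj]$. At each passage, Lemma~\ref{geo}(1) shows that the image of a slice is a Lipschitz graph, so its part corresponding to $B'$ has volume at most $C\lambda^{\dim F}$. The Jacobian is at least $C^{-1}e^{cj}$, and Fubini's theorem concludes.

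(2) At its first visit to $\Sigma^0$ the path is in the core of a $\lambda$-cell $Q$. By (b), the law of its future is at most $Ca_\lambda^{-d}$ times the one obtained by starting from $m|_Q$. So (1) settles $j\leq j_3$. Next, the path visits $\Sigma^0$ at some step $i\in(j_3-n_*,j_3]$, and at such a step each $\lambda$-cell has probability at most $\ell^Ce^{-cj_3}$. By (b), the law of $x_{i+1}$ on the event $\{x_i\in\Sigma^0\}$ has density at most $\ell^C\lambda^{-d}e^{-cj_3}$. As $m$ is invariant, this bound persists at all later steps.
\end{proof}

A $\lambda$-cell is \emph{recurrent} if some path visits it twice within $j_1$ steps, where the parameters of the scales up to $\lambda$ may be chosen arbitrarily at each step. This notion depends only on the scales larger than $\lambda$.

\begin{lemma}\label{rec}
With probability $1-o(1)$, each small scale has at most $e^{Cu/b}=\lambda^{-o(1)}$ recurrent cells.
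\end{lemma}

\begin{proof}
Freeze all the scales and fix $x_0$. Let $\rho_j$ be the minimum of $1$ and the mutual distances of $x_0,\dots,x_j$. We show by induction that, for a constant $C_1$,
$$\PP(\rho_j\leq s)\leq\ell^{C_1j}s^d\qquad(s\geq\delta,\ 0\leq j\leq\ell).$$
We may assume $s<1$. The event $\rho_{j-1}\leq Cs$ is covered by induction. Otherwise $|x_j-x_i|\leq s$ for some $i<j$. Let $k<j$ be the last step with $x_k\in\Sigma^0$. Then $i<k$, and $x_k,\dots,x_j$ lie in different pieces.

Fix $k$ and a dyadic number $w\geq Cs/2$, and consider the event $\rho_k\in(w,2w]$. Take the largest scale $\lambda<w/\sqrt d$, so that $\lambda\geq cw/\ell$, and a $\lambda$-cell $Q$ whose core contains $x_k$. This cell contains no earlier point, so $\xi_Q$ is still uniform given $x_0,\dots,x_k$ and all other parameters. If $x_{k+1},\dots,x_{j-1}$ avoid $Q$, then $x_j$ is the image of $x_{k+1}$ by a measure-preserving map that does not depend on $\xi_Q$. By (b), our event has conditional probability at most $Cj(s/a_\lambda)^d\leq\ell^C(s/w)^d$. Multiply by $\PP(\rho_k\leq2w)\leq\ell^{C_1(j-1)}(2w)^d$ and sum over $k$ and the $O(\ell)$ values of $w$. This completes the induction.

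By \eqref{gron}, every point $x_0$ of a recurrent cell has $\rho_j\leq\lambda e^{Cj_1}$ for $j=\lceil Cj_1\rceil$. So the expected number of recurrent cells is at most $\ell^{Cj_1}=e^{Cu/b}$. Markov's inequality finishes the proof.
\end{proof}

We will reveal parameters progressively. The set of revealed cells will always have the following property: changing the parameters outside it changes neither the set nor the data observed so far. Conditionally on what has been revealed, the other parameters are then still independent and uniform.

Let $\Gamma$ be a set of $\lambda$-cells. A point of $\Sigma$ is \emph{free} for $\Gamma$ if no path from it meets a cell of $\Gamma$ at a step $0\leq j\leq j_2$, whatever the parameters of the scales up to $\lambda$ at each step.

\begin{lemma}\label{couple}
Let $\lambda$ be small and fix the parameters of the other scales; if $\lambda>\delta$, the scale $\delta$ may be refreshed instead. Let $\Gamma$ be a set of at most $\exp(u/b^{3/4})$ $\lambda$-cells that includes the recurrent ones, and fix their parameters too. Let the other parameters of scale $\lambda$ be random and frozen. Then the path from a free point can be coupled with the path in which $\lambda$ is refreshed so that, with probability at least $1-T_\lambda^{-3}$, they coincide and avoid $\Gamma$ for $T_\lambda$ steps.
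\end{lemma}

\begin{proof}
The paths can be made to agree until the refreshed one meets $\Gamma$ or visits a $\lambda$-cell twice. A second visit within $j_1$ steps can occur only in $\Gamma$, and $\Gamma$ is not met in the first $j_2$ steps. By Lemma~\ref{spread}(2) and the Markov property, the remaining events have probability at most
$$\ell^C\big(T_\lambda|\Gamma|e^{-cj_2}+T_\lambda^2e^{-cj_1}\big)\leq T_\lambda^{-3}.\qedhere$$
\end{proof}

Here is a criterion for being free. Consider a trajectory starting on $\Sigma$ that passes within $C\lambda$ of a point $x_*$ during its first step. Set the parameters of the scales up to $\lambda$ to zero, and let $\Gamma^+$ be the union of the resulting orbit arcs, of duration $Cj_2$ in both directions, through $x_*$ and through the centers of the cells of $\Gamma$. Let $x_j$ be the first point of the path reached at or after time $t$. Suppose that $x_j$ is not free for the union of $\Gamma$ and the $\lambda$-cells visited by $x_0,\dots,x_{j-1}$. Then
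\begin{equation}\label{free}
d\big(x(t),\ \Gamma^+\cup x([0,t-t_0])\big)\leq R,\qquad R=\lambda e^{Cj_2}=\lambda^{1-o(1)}.
\end{equation}
Indeed, suppose that a continuation enters one of these cells at a time $s\leq t+Cj_2$, and go back by the time $s-t$ using \eqref{gron}. If the cell is in $\Gamma$, then $x(t)$ is within $R$ of $\Gamma^+$. If it was visited at an earlier time $s'$, then $s-s'>t_0$. So $x(t)$ is within $R$ of $x(t-s+s')$, or of the arc through $x_*$ when $t-s+s'<0$.

\begin{lemma}\label{self}
With probability $1-o(1)$ the following holds for all small scales $\lambda>\delta$. The chain started uniformly in a nonrecurrent $\lambda$-cell $Q$ returns to $Q$ within $T_\lambda$ steps with probability $p_Q\leq1/T_\lambda$.
\end{lemma}

\begin{proof}
Fix the other frozen scales, with the bound of Lemma~\ref{rec} at scale $\lambda$. Then $\EE p_Q^\ell$ is the probability that $\ell$ paths, independent given the frozen parameters, all return. Run them one after the other. Before each run, let $\Gamma$ consist of $Q$, the recurrent cells and the $\lambda$-cells visited so far, and reveal their parameters. Note that $|\Gamma|\leq e^{Cu/b}$.

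The new path cannot return within $j_1$ steps. By Lemma~\ref{spread}(1), it returns by step $j_3$ with probability at most $Ce^{-cj_1}$. Suppose that no $x_j$ with $j\leq j_3$ is free for $\Gamma$ together with the cells of its own past. Take the center of $Q$ as $x_*$. Iterating \eqref{free} shows that $x_{j_3}$ is within $C\ell R$ of $\Gamma^+$. This confines it to $\lambda^{-o(1)}$ given balls of radius $\lambda$, which has probability at most $\lambda^{c}$ by Lemma~\ref{spread}(1). Otherwise we apply Lemma~\ref{couple} at the first free point.

Altogether the conditional probability of a return is at most $T_\lambda^{-2}$. Hence $\EE p_Q^\ell\leq T_\lambda^{-2\ell}$ and $\PP(p_Q>1/T_\lambda)\leq T_\lambda^{-\ell}$. There are only $e^{C\ell}$ cells.
\end{proof}

\subsection{Almost invariant sets}

Let $K$ be the operator of the chain. For measurable $A\subset\Sigma$ put
$$\partial A=\PP_m\big(\one_A(x_0)\neq\one_A(x_1)\big).$$
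We say that $I(v,\kappa)$ holds if $\partial A\geq\kappa\,m(A)$ whenever $m(A)\leq v$. By (b), the kernel of $K^{n_*}$ is bounded by $Ca_\delta^{-d}$. In particular $I(ca_\delta^d,c)$ always holds. The next lemma is the classical argument of Cheeger and Faber--Krahn.

\begin{lemma}\label{cheeger}
For $\kappa\leq1$ there is a convex combination $G$ of the $K^j$ with $n_*\leq j\leq C\ell\kappa^{-2}$, whose coefficients depend only on $\kappa$ and $\ell$, such that $I(v,\kappa)$ implies that the kernel of $G$ is at most $4/v$. Moreover, $I(1/2,\kappa)$ implies $\langle f-Kf,f\rangle\geq\kappa^2\|f\|_2^2/8$ whenever $\int f\,dm=0$.
\end{lemma}

\begin{proof}
Let $f\geq0$ and $m(f>0)\leq v$. Applying $I(v,\kappa)$ to the level sets of $f^2$, and then the Cauchy--Schwarz inequality, we get
$$\kappa\|f\|_2^2\leq\EE_m|f^2(x_0)-f^2(x_1)|\leq2\|f\|_2\,\big(2\langle f-Kf,f\rangle\big)^{1/2}.$$
Splitting a function at its median gives the second assertion. For $L=(1+K)/2$ we also get $\|Lf\|_2^2\leq(1-\kappa^2/16)\|f\|_2^2$. If $\rho$ is a probability density, this applies to $f=(\rho-1/v)_+$, and $(L\rho-1/v)_+\leq Lf$. So $\rho\leq Ca_\delta^{-d}$ implies $\|L^k\rho\|_2\leq2v^{-1/2}$ for $k=\lceil C\ell\kappa^{-2}\rceil$. The same holds for the adjoint of $L$. Take $G=K^{n_*}L^{2k}K^{n_*}$.
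\end{proof}

Put $\theta=2^{-d-1}$. A $\lambda$-cell is \emph{mixed} for $A$ if its core contains a ball of radius $a_\lambda/4$ in which $A$ and its complement both have relative measure at least $\theta$. It is \emph{half-mixed} if this holds with $\theta/2$.

The next lemma is the key step. An almost invariant set is determined by a few sample points, whereas each mixed cell imposes an independent constraint on it.

\begin{lemma}\label{mixed}
Fix $v\geq\delta^{2d}$, $\kappa\geq e^{-\sqrt\ell}$ and a small scale $\lambda>\delta$. Outside an event of probability $e^{-c\ell^2}$, the following is true. If $I(v,\kappa)$ and the conclusions of Lemmas~\ref{rec} and~\ref{self} hold, then for every measurable $A$ the number of mixed $\lambda$-cells is at most
$$\lambda^{-o(1)}+\ell^C\kappa^{-4}\big(1+m(A)/v+\lambda^{-d}\,\partial A\big).$$
\end{lemma}

\begin{proof}
It suffices to count the nonrecurrent mixed cells of one layer. Write $a=a_\lambda$, and let $k\leq C\ell\kappa^{-2}$ be the largest power of $K$ in $G$. Put $\varepsilon=c_1\ell^{-3d}$, with $c_1$ small, and $p=\varepsilon/(20(k+1))$. We use two auxiliary random objects, independent of everything else. The first is a set $\cS$ containing each cell of the layer independently with probability $p$. The second is a sequence of independent points $z_1,\dots,z_n$ with law $m$, where $n=\lceil\ell^2/v\rceil$.

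Let $G^+$ be the part of the kernel of $G$ coming from the paths whose points $x_0,\dots,x_{j-1}$ avoid the cells of $\cS$. Let $G^-$ be the part of the adjoint kernel coming from the backward paths whose points $x_{-1},\dots,x_{-j}$ avoid them. For $I\subset\{1,\dots,n\}$ put
$$A_I^\pm=\Big\{x:\ \frac1n\sum_{i\in I}G^\pm(x,z_i)>\frac12\Big\}.$$
Start the chain uniformly in a cell $Q\in\cS$. Call $Q$ \emph{clean} if the probabilities of meeting $\cS$ at a step in $[1,k+1]$ and at a step in $[-k,-1]$ add up to at most $\varepsilon$. By (a), neither the sets $A_I^\pm$ nor the family of clean cells depends on the parameters of the cells of $\cS$.

\emph{Step 1: the constraints.} Let $n_I$ be the number of clean cells that are half-mixed for $A_I^-$, and put
$$\Delta_I(Q)=\PP_m\big(x_0\in Q,\ \one_{A_I^-}(x_0)\neq\one_{A_I^+}(x_1)\big)\leq\lambda^d.$$
Condition on everything except the parameters of $\cS$. The variables $\Delta_I(Q)$, $Q\in\cS$, are then independent. If $Q$ is half-mixed for $A_I^-$, integrate \eqref{overlap}, for the set $A_I^+$, over the pairs $x\in A_I^-$, $x'\notin A_I^-$ of the corresponding ball. This gives $\EE\Delta_I(Q)\geq2c_2a^d$, where $c_2$ depends only on $d$. So $\Delta_I(Q)\geq c_2a^d$ with probability at least $2q$, where $q=c_2\ell^{-3d}/2$. By the exponential Markov inequality,
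\begin{equation}\label{count}
\#\{Q\text{ clean}:\ \Delta_I(Q)\geq c_2a^d\}\geq qn_I-\ell^2(|I|+1)
\end{equation}
fails with probability at most $e^{-\ell^2(|I|+1)}$. As $n\leq e^{C\ell}$, the sum of these bounds over all $I$ is at most $2e^{-\ell^2}$. Hence, outside an event of probability $2e^{-\ell^2/2}$, the frozen parameters are such that \eqref{count} holds for all $I$ with auxiliary probability at least $1-e^{-\ell^2/2}$. Fix such parameters, satisfying the hypotheses of the lemma.

\emph{Step 2: sampling $A$.} Given $A$, take $I=\{i:z_i\in A\}$. The sum defining $A_I^\pm$ has mean $G^\pm\one_A(x)\leq1$, and its terms are independent and lie in $[0,4\ell^{-2}]$. By Bernstein's inequality it is within $1/4$ of its mean, except with probability $e^{-c\ell^2}$. Also, $|G^\pm\one_A(x)-\one_A(x)|$ is at most the probability that the corresponding path from $x$ meets $\cS$, or changes the value of $\one_A$, within $k$ steps. Therefore each clean cell satisfies
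$$m\big(Q\cap(A\triangle A_I^-)\big)+\PP_m\big(x_0\in Q,\ \one_A(x_0)\neq\one_{A_I^+}(x_1)\big)\leq4\varepsilon\lambda^d+e_Q,$$
where $e_Q\geq0$ and the auxiliary expectation of $\sum e_Q$ is at most $Ck\,\partial A+Ce^{-c\ell^2}$.

Let $J$ be the number of clean cells with $e_Q\geq c_1a^d$. In every other clean cell the left side is at most $5c_1a^d$. If $c_1$ is small, such a cell has $\Delta_I(Q)<c_2a^d$, and it is half-mixed for $A_I^-$ whenever it is mixed for $A$. So, when \eqref{count} holds, the number of clean cells mixed for $A$ is at most
$$J+n_I\leq J+q^{-1}\big(J+\ell^2(|I|+1)\big).$$

\emph{Step 3: averaging.} The failure of \eqref{count} contributes less than $1$ to the auxiliary expectation of this number, and $\EE|I|=n\,m(A)$. So that expectation is at most
$$\ell^C\big(1+m(A)/v+k\lambda^{-d}\partial A\big).$$
On the other hand, let $Q$ be nonrecurrent and condition on $Q\in\cS$. By Lemma~\ref{self} and stationarity, the sum of the two probabilities in the definition of a clean cell has mean at most $(2k+1)(p+1/T_\lambda)\leq\varepsilon/2$. Thus $Q$ belongs to $\cS$ and is clean with probability at least $p/2$. Dividing by $p/2$ gives the result.
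\end{proof}

\begin{lemma}\label{iso}
Let $v_*=\exp(-\ell/b^3)$. With probability $1-o(1)$, the property $I(1/2,v_*^5)$ holds.
\end{lemma}

\begin{proof}
We use Lemma~\ref{mixed} for all small scales and for a deterministic list of $O(\log b)$ pairs $(v,\kappa)$. The exceptional events have total probability $o(1)$.

Think of $A$ and its complement as two colours. Let $\Xi_\lambda$ be the set of $x\in\Sigma^0$ such that the colour opposite to that of $x$ has relative measure at least $\theta$ in $B(x,a_\lambda/4)$. Integrating \eqref{overlap} at the scale $\delta$ gives $m(\Xi_\delta)\leq C\,\partial A$. If $x\in\Xi_\lambda\setminus\Xi_{\lambda/2}$, then the colour of $x$ has relative measure at least $2^{-d}(1-\theta)\geq\theta$ in that ball, so $x$ lies in a mixed $\lambda$-cell. Summing over the scales, we see that $I(v,\kappa)$ implies, for $m(A)\geq v$ and every small $\lambda$,
\begin{equation}\label{xi}
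m(\Xi_\lambda)\leq\ell^C\kappa^{-4}\big(\lambda^{d-o(1)}m(A)/v+\partial A\big).
\end{equation}
The first term in the parenthesis is absent when $\lambda=\delta$.

\emph{Small sets.} We claim that there are constants $\sigma>0$ and $C_2$ such that, for $ca_\delta^d\leq v\leq v_*$ and $\kappa\geq e^{-\sqrt\ell}$,
$$I(v,\kappa)\ \Longrightarrow\ I(v^{1-\sigma},\kappa^4\ell^{-C_2}).$$
Suppose that $v<m(A)\leq v^{1-\sigma}$ and $\partial A<\kappa^4\ell^{-C_2}m(A)$. Let $\lambda$ be the largest scale with $\lambda^d\leq v^{1+\sigma}$, or $\delta$ if there is none. It is small, and $cv^{1+\sigma}\leq\lambda^d\leq\ell^Cv$. By \eqref{xi}, $m(\Xi_\lambda)=o(m(A))$.

The set $A$ fills most of $B(x,a_\lambda/4)$ for each $x$ in $B=(A\cap\Sigma^0)\setminus\Xi_\lambda$. So $B$ is covered by $J\leq\ell^Cm(A)\lambda^{-d}\leq\ell^Cv^{-2\sigma}$ balls of radius $\lambda$. Consider the event that a stationary path visits $B$ at a step in $[0,n_*)$ and at a step in $(j_3-n_*,j_3]$. Its probability is at least
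$$m(A)-j_3\,\partial A-2n_*m(\Xi_\lambda)\geq m(A)/2.$$
By Lemma~\ref{spread}(1), it is at most $CJ^2\lambda^{d+c}\leq\ell^Cv^{c/d-2\sigma}m(A)$. For small $\sigma$ this is a contradiction, and the claim is proved.

Starting from $I(ca_\delta^d,c)$, we reach $v_*$ after $O(\log b)$ applications of the claim. Throughout, $\kappa\geq\exp(-b^C)\geq e^{-\sqrt\ell}$. So $I(v_*,\exp(-b^C))$ holds.

\emph{Large sets.} Suppose that $v_*<m(A)\leq1/2$ and $\partial A<v_*^5$. Let $\lambda$ be the largest scale below $v_*^3$. By \eqref{xi}, $m(\Xi_\lambda)\leq v_*^{5-o(1)}$. Two points of $\Sigma^0\setminus\Xi_\lambda$ within distance $a_\lambda/8$ have the same colour, because their balls of radius $a_\lambda/4$ share a subset of relative measure $2\theta$. Join two random points of one of the cubes forming $\Sigma^0$ by $O(1/a_\lambda)$ equally spaced points. Each of these has a bounded density. So the minority colour of that cube has measure at most $Cm(\Xi_\lambda)/a_\lambda\leq v_*^{2-o(1)}$.

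Link two of the cubes when an orbit of $X$ meets both interiors. As $M$ is connected, so is this graph. For linked cubes, a set of measure at least $c$ is carried by the chain from one to the other in a bounded number of steps. Hence all the cubes have the same majority colour. Since every path meets $\Sigma^0$ within $n_*$ steps, the other colour has total measure at most $v_*^{2-o(1)}$. This contradicts $v_*<m(A)\leq1/2$.
\end{proof}

\subsection{Freezing the finest scale}

Fix parameters at the scales larger than $\delta$ that satisfy Lemmas~\ref{rec} and~\ref{iso}. Put $T=v_*^{-21}$, so that $T=T_\delta^{o(1)}$. For fixed $\beta>0$, we first check the following.
\begin{description}
\item (c) From any starting point, the trajectory of the chain is $\beta$-typical on $[0,T]$ with probability $1-o(1)$.
\end{description}
By Lemma~\ref{cheeger}, the chain has density at most $8$ after a random number $o(T)$ of steps, so we may assume that it is stationary. If $f$ is bounded and has mean zero, the same lemma gives $f=h-Kh$ with $\|h\|_2\leq Cv_*^{-10}$. The usual martingale decomposition yields
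$$\EE_m\Big(\sum_{j<k}f(x_j)\Big)^2\leq CTv_*^{-20}=o(T^2)\qquad(k\leq CT).$$
As $f$ is bounded, all these sums are $o(T)$ with probability $1-o(1)$. Take for $f(x)$ the integral, along the $X$-arc from $\Pi^{-1}x$ to $x$, of a Lipschitz function of $\mu$-mean zero. Finitely many such functions suffice, and (c) follows.

Let $\varphi,\chi$ be as in Proposition~\ref{P2}, and use the notation of Lemma~\ref{geo}.

\begin{lemma}[Main perturbation lemma]\label{freeze}
Let $\beta,\eta>0$. If $\ell$ is large, the parameters of scale $\delta$ can be chosen so that $Z$ satisfies Proposition~\ref{P2}(1) and has a neighbourhood $\cV$ in $\Xa$ with the following property. For $Y\in\cV$, in every disc $D(x,t,r_0)$ with $t\geq CT$ hyperbolic, the points whose orbit is not $\beta$-typical on $[0,T]$ have relative measure at most $\eta$.
\end{lemma}

\begin{proof}
Choose these parameters at random. A point with law $m$ is free for the recurrent $\delta$-cells with probability $1-o(1)$, by \eqref{gron}. So Lemma~\ref{couple}, (c) and Markov's inequality give Proposition~\ref{P2}(1) with probability $1-o(1)$.

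Let $T'=C_3T$, with $C_3$ large. Fix a point $x_*\in M$ and reveal the $\delta$-cells visited by its orbit during $[0,T']$. Here and below, an arc is extended to the preceding and following crossings of $\Sigma$, and we reveal the cells at all its crossings but the last. Assume that $T'$ is almost hyperbolic for $x_*$. Let $D_*=D(x_*,T',2r_0)$ be the disc obtained from the flat disc of radius $r_0$ in $F_{x_*}$. Let $q$ be the proportion of points of $D_*$, measured in its base ball, whose orbit is not $\beta/2$-typical on $[0,T]$. We claim that
\begin{equation}\label{moment}
\EE q^k\leq o(1)^k,\qquad k=\lceil T^2\rceil.
\end{equation}

For $\zeta$ in the base ball, let $y(\zeta)\in D_*$ be the point above it. The \emph{history} of $\zeta$ is the orbit arc from the flat disc to $y(\zeta)$. By Lemma~\ref{geo}(1), it is the only orbit arc that starts on the flat disc, stays in the tube and ends above $\zeta$. So it does not change when we modify unrevealed cells that it does not visit, and it can be revealed by revealing $O(T)$ cells.

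Take independent uniform points $\zeta_1,\dots,\zeta_k$. For each in turn, reveal its history and then its future during time $T$. Let $\Gamma$ be the set of cells revealed before $\zeta_i$ is drawn, the recurrent ones included. Its size is at most $e^{C\ell/b}$. Suppose that the first point of $\Sigma$ after $y(\zeta_i)$ is not free for $\Gamma$ together with the cells of the history. By \eqref{free}, $y(\zeta_i)$ is within $R=\delta^{1-o(1)}$ of $\Gamma^+$, or of $Z^{-s}y(\zeta_i)$ for some $s\in[t_0,T'+C]$. We bound the measure of these two sets of $\zeta$, for arbitrary values of the unrevealed parameters.

The first set is covered by $\delta^{-o(1)}$ balls of radius $CR$. For the second, we may assume that $s$ exceeds a large constant, after replacing $s$ by a multiple and $R$ by $CR$. Suppose that $\zeta$ and $\zeta'$ have such returns at times in one short interval of fixed length around $s$. Backward contraction gives
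$$|\zeta-\zeta'|\leq CR+Ce^{-\chi s/2}|\zeta-\zeta'|,$$
so $|\zeta-\zeta'|\leq CR$. Hence the second set is covered by $CT$ balls of radius $CR$.

Thus the point is free with conditional probability $1-o(1)$. By Lemma~\ref{couple} and (c), the orbit of $y(\zeta_i)$ is then $\beta/2$-typical with conditional probability $1-o(1)$. This proves \eqref{moment}.

For any fixed $\eta'>0$ it follows that $\PP(q>\eta')\leq e^{-T^2}$. An $e^{-CT'}$-net of $M$ has $e^{O(T)}$ points. So we can choose the parameters so that $q\leq\eta'$ at all points $x_*$ of the net for which $T'$ is almost hyperbolic.

Finally, let $Y$ be very close to $Z$ and let $t\geq2T'$ be hyperbolic for $x$. Choose a point $x_*$ of the net next to $Y^{t-T'}x$. Then $T'$ is almost hyperbolic for $x_*$ under $Z$. By Lemma~\ref{geo}(3), the disc $D(x,t,r_0)$ embeds in $D_*$ with displacement at most $e^{-cT'}$. As $C_3$ is large, the $Y$-orbit and the $Z$-orbit of corresponding points remain $o(1)$-close during time $T$. It suffices to take $\eta'=\eta/C$.
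\end{proof}

\section{Proof of Proposition~\ref{P2}}\label{main}

Apply Lemma~\ref{freeze} with $\beta/3$ and with a small $\eta$, to be chosen independently of $\ell$. It remains to prove item (2). Shrink $\cV$ so that $\|Y-Z\|_{C^1}\leq c/T$ on it.

\emph{Distortion.} By \eqref{size}, $DY$ has modulus of continuity
$$\omega(s)=Cs+C\ell^{-2}\min(1,s/\delta)+2c/T.$$
Consider the holonomy of Lemma~\ref{geo}(2) over a time $t$, and two points of its domain. At time $j$ their distance is at most $s_j=Ce^{-\chi(t-j)/2}$. Domination contracts the planes of the cone, so their tangent planes at time $j$ differ by at most $Ce^{-cj}+C\sum_{i\leq j}e^{-c(j-i)}\omega(s_i)$. Only $O(\ell)$ of the $s_j$ exceed $\delta$, so $\sum_j\omega(s_j)\leq C+2ct/T$. Hence, if $c$ is small, the Jacobians at the two points have ratio at most
\begin{equation}\label{dist}
Ce^{t/T},
\end{equation}
with $C$ independent of $\ell$.

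\emph{A tree of discs.} Let $D$ be an $F$-manifold. Its points with unbounded hyperbolic times are covered by countably many sets $V(x,t,r_0/2)$ with $t\geq CT$ hyperbolic. Take one of these pairs $(x,t)$ as a root. We define the children of a node $(x,t)$ as follows.

For $y\in V(x,t,r_0/2)$, let $t(y)$ be its first hyperbolic time not smaller than $t+T$, if there is one. Since $T$ is large, $V(y,t(y),r_0)\subset V(x,t,r_0)$. By backward contraction there is a constant $r_1>0$ with this property: if $V(y,t(y),r_1)$ meets $V(y',t(y'),r_1)$ and $t(y')\leq t(y)+1$, then $y\in V(y',t(y'),r_0/2)$. Select a maximal disjoint family of sets $V(y,t(y),r_1)$, in increasing order of $\lfloor t(y)\rfloor$. The selected pairs $(y,t(y))$ are the children. Their sets $V(y,t(y),r_0/2)$ cover all the points where $t(\cdot)$ is defined.

The \emph{weight} of a child is the relative measure, in $D(x,t,r_0)$, of the image of $V(y,t(y),r_1)$. The weights of the children add up to at most $1$. A child is \emph{bad} if the orbit of $y$ is not $2\beta/3$-typical on $[t,t+T]$. By shadowing and Lemma~\ref{freeze}, the weights of the bad children add up to at most $\eta$.

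\emph{Large deviations.} Consider a branch $(x_1,t_1),\dots,(x_k,t_k)$ from the root, with weights $w_2,\dots,w_k$. Apply \eqref{dist} to each of its steps. The image of $V(x_k,t_k,r_0)$ in the disc of the root then has relative measure at most $C^ke^{t_k/T}w_2\cdots w_k$. If $j\leq t_k/T<j+1$, then $k\leq j+1$. So the branches with this value of $j$ and with at least $\beta j$ bad nodes account for a total measure of at most
$$(j+1)(2eC)^{j+1}\eta^{\beta j}.$$
Choose $\eta$ with $2eC\eta^\beta<1$. By the Borel--Cantelli lemma, almost every point belongs to only finitely many of these sets.

Each point of $V(x_1,t_1,r_0/2)$ with unbounded hyperbolic times follows an infinite branch. Along the orbit of $x_{i+1}$ we have $S(t_{i+1})=S^*(t_{i+1})=S^*(t_i+T)$. By shadowing, these equalities hold for our point up to an error $C\leq\beta T$, and so does $S(t_1)=S^*(t_1)$. Also, its segment $[t_i,t_i+T]$ is $\beta$-typical unless $(x_{i+1},t_{i+1})$ is bad. This proves Proposition~\ref{P2}.\qed

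\section{Proofs of Propositions~\ref{P1} and~\ref{P3}}\label{rest}

\subsection{Proof of Proposition~\ref{P1}}

We follow \cite{BR1}, using a version of Franks' lemma whose constant does not involve higher derivatives. The cut-off formula in its proof is also used in \cite{TL}.

\begin{lemma}\label{franks}
Let $\gamma$ be a smooth embedded closed curve and $H$ a smooth field of traceless endomorphisms of its normal bundle. There is a smooth divergence-free field $W$, vanishing on $\gamma$ and with normal derivative $H$, such that $\|W\|_{C^1}\leq C\sup\|H\|$. The constant depends only on $M$.
\end{lemma}

\begin{proof}
In tubular coordinates $(t,w)$, with volume density $\rho$, let $\alpha$ be a fixed cut-off function equal to $1$ near $0$. Put
$$W_i=\frac1{\rho\,d}\sum_{j=1}^d\partial_{w_j}\Big(\rho\,\alpha(|w|/r)\big((Hw)_iw_j-(Hw)_jw_i\big)\Big).$$
This does not depend on the orthonormal frame of the fibres, and it is divergence-free by antisymmetry. Since $\mathrm{tr}\,H=0$, we have $W=Hw+O(|w|^2)$ near $\gamma$. Its first derivatives are bounded by $C\sup\|H\|+O(r)$, so it suffices to take $r$ small.
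\end{proof}

We use three known results.
\begin{itemize}
\item A field in $\cT$ has no singularities (\cite[Theorem 1.1]{BR1}).
\item Suppose that a field in $\Xm$ has a periodic orbit, of period larger than $1$, whose linear Poincar\'e map has only eigenvalues of modulus one. Then it is approximated in $\Xm$ by fields with a small invariant tubular neighbourhood of that orbit (\cite[Lemma 3.4]{BR1}).
\item Given a dimension, a bound and $\varepsilon>0$, there is $k$ with the following property. A periodic sequence of linear maps of sufficiently large period, which satisfy this bound together with their inverses, either has a splitting dominated by a factor $2$ in $k$ steps, or has an $\varepsilon$-perturbation whose product has all its eigenvalues of the same modulus (\cite[Theorem 2.2]{BGV}, in its quantitative form).
\end{itemize}

Let $X\in\cT$. By Zuppa's theorem and the conservative closing lemma (\cite{PR}), there are smooth $X_j\to X$ with periodic orbits $\gamma_j\to M$ in the Hausdorff distance. Cut $\gamma_j$ into arcs of equal duration, tending to $1$, with linear Poincar\'e maps $A_i$. These maps and their inverses are bounded independently of $j$.

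Fix a small $\varepsilon$, and suppose that the second alternative holds for some large $j$. After multiplication by scalars, the perturbed maps are $A_ie^{H_i}$, with $H_i$ traceless and $\|H_i\|\leq C\varepsilon$. Their product has only eigenvalues of modulus one. On the $i$th arc take $H=\alpha_0(t)P^t_{X_j}H_iP^{-t}_{X_j}$, where $\alpha_0$ is a bump function of integral one. Lemma~\ref{franks} gives a field that is $C\varepsilon$-close to $X_j$ and realizes the maps $A_ie^{H_i}$, with $C$ independent of $j$. This field is approximated by nontransitive ones, which contradicts $X\in\cT$ if $\varepsilon$ is small.

So the $\gamma_j$ carry dominated splittings with uniform constants. Along a subsequence their index is constant, and their limit is a dominated splitting for $X$ over $M$.\qed

\subsection{Proof of Proposition~\ref{P3}}

For each $\beta$, the fields of $\cD$ that satisfy Proposition~\ref{P2}(1) for some $T$ form an open set, and this set is dense by that proposition. For such a field and a $1$-Lipschitz function $f$, some time average of $f$ is $C\beta$-close to $\int f\,d\mu$ in $L^1$. So is the conditional expectation of $f$ on the invariant sets. Hence generic fields of $\cD$ are ergodic.

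For hyperbolicity we follow the scheme of \cite{BFP} and \cite{BR3}. The next lemma is the argument of Baraviera and Bonatti (\cite{BB}). Its version for flows in \cite{BR2} is stated for stably ergodic fields, so we include a proof. For an invariant bundle $B$, let $J_B$ be the integral of the sum of its Lyapunov exponents.

\begin{lemma}\label{bb}
Let $X\in\cD$ be smooth, with a dominated splitting $E\oplus E'\oplus F$ in which $E'$ and $F$ are nonzero. Then arbitrarily $C^1$-small conservative perturbations change $J_{E'}$.
\end{lemma}

\begin{proof}
There is a nonperiodic point. Otherwise, by Baire's theorem, some local return map would be the identity on an open set, against domination. Take a section through this point, with flux-preserving coordinates in which the three bundles are coordinate subspaces at the origin.

Let $h$ be the time-one map of a small, compactly supported, divergence-free field on $\mathbb{R}^d$. Choose it so that $h$ preserves the $E$-coordinate and $j_F=\det(\partial h_F/\partial x_F)$ is not constant. Each map $x_F\mapsto h_F$ is a compactly supported diffeomorphism, so $\int(j_F-1)=0$ and hence $\int\log j_F<0$. The analogous determinant $j_{E'\oplus F}$ is identically $1$.

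Rescale $h$ by a factor $s$ and realize it in a flowbox, as in Section~\ref{pl}. For computing exponents, the new flow is that of $X$ with a jump by the rescaled map at the section. Let $B$ be $F$ or $E'\oplus F$. We measure volumes in the continuation of $B$ by projecting onto $B$ along the complementary invariant bundle of $X$. The Jacobian then changes only at the jumps. As $s\to0$ the return time to the support tends to infinity. So, by domination, the continuation of $B$ tends uniformly to $B$ just before a jump. Therefore $J_B$ changes by $s^d(\int\log j_B+o(1))$, and $J_{E'}=J_{E'\oplus F}-J_F$ increases.
\end{proof}

Dominated splittings persist under perturbation. So the dimensions of the bundles $E_1,\dots,E_k$ of the finest dominated splitting are locally constant on an open and dense subset of $\cD$, and there the $J_{E_i}$ are continuous. The strongest bundle has $J_{E_k}>0$. By Lemma~\ref{bb}, all the $J_{E_i}$ are nonzero on an open and dense subset.

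Finally we use the Bochi--Viana theorem for flows (\cite[Theorem 1 and its proof]{BR3}). It states that, for generic $X\in\Xm$ and almost every point, each gap between consecutive Lyapunov exponents of the linear Poincar\'e flow corresponds to a dominated splitting of that index along the orbit. If $X\in\cD$ is also ergodic, almost every orbit is dense, and these splittings extend to $M$. So each $E_i$ carries a single exponent, namely $J_{E_i}/\dim E_i\neq0$. Grouping the bundles by sign shows that $X$ is nonuniformly Anosov.\qed

\end{document}
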